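\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{defn}[theo]{Definition}
\newtheorem{remark}[theo]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}

\newcommand{\Pn}{\mathbb{P}_n}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{Learning random automata from uniformly random examples}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper considers the problem of learning a deterministic finite automaton with $n$ states and random transitions, when the only data are uniformly random words of a given length, each marked as accepted or rejected. It is shown that the problem can be solved in polynomial time. With high probability over the transitions, the algorithm works for every initial state, every set of accepting states and every word length, and its output is itself an automaton. The proof couples the automaton with a tree to show that two copies driven by the same random word have exactly one slowly decaying mode, whose eigenvalue is
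$$\lambda = 1-\frac{1+o(1)}{n}.$$
Cancelling this mode recovers the behavior of individual states from statistics of suffixes of logarithmic length. Moreover, we obtain precise asymptotics for the time at which the two copies meet, which is asymptotically exponential with mean $n$.

\vspace{5mm}

\noindent {\em Keywords:} random automata, PAC learning, statistical queries, random directed graphs, stationary distribution, meeting times, couplings.
\end{abstract}

\section{Introduction}

Inferring a finite automaton from examples of its behavior is one of the oldest problems in learning theory. A learner who may ask membership and equivalence queries can do so in polynomial time \cite{Angluin}. A learner who only receives random examples cannot, under standard cryptographic assumptions \cite{KV}. Assuming the existence of local pseudorandom generators, the problem stays hard when the examples are uniformly distributed \cite{DV}. The automata in these hardness results are carefully designed, which leaves open what happens for a typical one.

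To state the question, let $V=\{1,\dots,n\}$ be a set of states and let $\Sigma$ be an alphabet of fixed size $r\geq 2$. A deterministic finite automaton (DFA) consists of a transition function $\delta:V\times\Sigma\to V$, an initial state $x_0$, and a labeling $y:V\to\{-1,1\}$ that marks the accepting states. Write $x\cdot w$ for the state reached from $x$ by reading the word $w$. An {\em example} is a pair
\begin{equation}\label{eq:example}
\big(w,\; y(x_0\cdot w)\big), \qquad w \text{ uniform on } \Sigma^m .
\end{equation}
The DFA is {\em random} if the $rn$ values of $\delta$ are independent and uniform on $V$.

\medskip
{\bf The learning problem for random automata:} {\em Is there a polynomial time algorithm that, given independent examples \eqref{eq:example} from a random DFA, predicts the label of a new uniform word with small error?}
\medskip

The known positive results give the learner more information. Trakhtenbrot and Barzdin \cite{TB} reconstruct a typical automaton from the labels of all words of length $O(\log n)$, and Lang \cite{Lang} found experimentally that a sparse sample of such short words is enough for approximate learning. Freund et al.\ \cite{Freund} learn automata with random labelings when the label of every prefix is shown. Angluin and Chen \cite{AC} recover a random DFA from uniform words when the final state, and not only its label, is shown. In the other direction, Angluin et al.\ \cite{AEKR} proved that random DFAs cannot be learned with polynomially many statistical queries if the distribution of the words is arbitrary. See also \cite{Balle} for a discussion of the problem.

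In their open problem at COLT 2017, Fish and Reyzin \cite{FR} pointed out that for uniform words neither a nontrivial lower bound nor an algorithm faster than brute force was known. They proposed to improve on brute force through a conjecture on the time at which two walks driven by the same random word meet. Quattropani and Sau \cite{QS} proved that walks driven by two {\em independent} words meet after an asymptotically geometric time with mean $n$, and left open the case of a common word.

However, a linear meeting time does not by itself give an efficient algorithm. It says that the label is essentially a function of the last $O(n)$ letters, and a table of this function has exponential size. To the best of our knowledge, no subexponential algorithm has been given for general $m$. In this work we give a polynomial one.

Part of our proof resembles in outline the analysis of PageRank by Chen, Litvak and Olvera-Cravioto \cite{CLO}. Their idea is that the solution of a linear system on a sparse random directed graph is determined, up to a polynomially small error, by $O(\log n)$ matrix iterations, and that these iterations can be computed by coupling the exploration of the graph with a tree. For the stationary distribution, which is PageRank without damping, related results appear in \cite{BCS,ABP,CCPQ}. We work with the graph of {\em pairs} of states, which has $n^2$ nodes but is built from only $rn$ random choices. There is no damping factor, so the contraction of the iterations has to come from the coupling as well.

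The paper makes two contributions. The first is a positive answer to the learning problem (Theorem~\ref{T.Main}). The second is a description of the pair dynamics (Proposition~\ref{P.OneMode}), which also settles the meeting time question for a common word (Theorem~\ref{T.Meeting}). Section~\ref{S.Overview} explains both results and how their proofs are arranged.

\section{Overview of the paper}\label{S.Overview}

We begin with an informal account. The precise statement of the main result is in Section~\ref{S.MainResult}.

\subsection{An overview of the main result}

For all but a vanishing fraction of the transition functions $\delta$, our algorithm uses $(n/\varepsilon)^{O(1)}$ examples and returns a DFA with error at most $\varepsilon$. The initial state and the labeling may be chosen by an adversary who knows $\delta$.

The information that we use is the following. Let $\pi$ be the stationary distribution of the state. Among the long words that end in a given suffix $z$, the final state has approximately the law $\pi\cdot z$, the image of $\pi$ under $z$. The average label of these words is therefore close to
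\begin{equation}\label{eq:g}
g(z)=\sum_{x\in V}\pi(x)\,y(x\cdot z).
\end{equation}
When $|z|=O(\log n)$, all these numbers can be estimated to any inverse polynomial accuracy. Each of them is an average over many states, and the difficulty is to separate the states.

Let $M_2$ be the transition matrix of two states that read the same random letter, and let $\pi_\Delta$ be the law of $(X,X)$ when $X$ has law $\pi$. We show that for every signed measure $\mu$ on $V^2$, with total mass $\mu(\one)$,
\begin{equation}\label{eq:informal}
\mu M_2^{t+1}-\lambda\,\mu M_2^{t}\approx(1-\lambda)\,\mu(\one)\,\pi_\Delta ,\qquad 1-\lambda\sim 1/n,
\end{equation}
with an error that is exponentially small in $t$ once $t$ exceeds a multiple of $\log n$. The two states need order $n$ steps to meet, yet \eqref{eq:informal} extracts their law after meeting from $O(\log n)$ steps.

We use this twice. With $\mu=\pi\otimes\pi$, it expresses the point mass at any recurrent state as an approximate combination of the vectors $\pi\cdot u$, $|u|=O(\log n)$, with polynomially bounded coefficients. With $\mu=\phi\otimes\phi$ and $\phi(\one)=0$, it shows that an error $\phi$ in our description of the current state contracts in mean square as letters are read. A linear filter built from the numbers \eqref{eq:g} can therefore follow the hidden state along a random word of any length.

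\subsection{Methodology}

After defining the model in Section~\ref{S.Model}, we proceed in three steps.

\begin{enumerate}
\item {\em Coupling with a tree} (Section~\ref{S.Coupling}). Reveal the automaton along a few words of logarithmic length, and count the steps at which it departs from a tree. This shows that most rows of a suitable matrix power are nearly equal and that no row has a large entry. Counting such coincidences goes back to \cite{BS}, and to \cite{FJRST} for tuples moved by random permutations. Our use of several independent words to treat all starting points at once follows \cite{BCS}.

\item {\em Finitely many iterations} (Section~\ref{S.Iterations}). Deduce that the iterations contract on the complement of one eigenvector. This gives \eqref{eq:informal} and the law of the meeting time.

\item {\em Reconstruction} (Section~\ref{S.Algorithm}). Build the filter and round it to an automaton. The matrices we use are the Hankel matrices of spectral learning \cite{Beimel,HKZ}, and windows of logarithmic length were used for certain hidden Markov models in \cite{SKLV}. The device of re-expressing the current state with small coefficients after each letter comes from \cite{KKMZ,LM}, where the learner may query prefixes of its choice. Here \eqref{eq:informal} takes the place of both the queries and the usual assumptions on singular values.
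\end{enumerate}

The proofs of the coupling lemmas and of one estimate for the filter are collected in Section~\ref{S.Proofs}.

\section{The random automaton model}\label{S.Model}

Throughout, $\delta$ is uniform among all maps $V\times\Sigma\to V$, and random words are uniform and independent of $\delta$. We write $P$ and $E$ for probability and expectation over everything, $\Pn$ for probability given $\delta$, and $\Av$ for the uniform average over a finite set. An event holds {\em with high probability} if its probability tends to one as $n\to\infty$. Implicit constants depend only on $r$, and $n$ is large in terms of $r$.

Signed measures are row vectors and functions are column vectors. We write $\mu(f)=\sum_x\mu(x)f(x)$, and $e_x$ for the point mass at $x$. If $\phi$ is a signed measure on $V$, then $\phi\cdot w$ is its image under $x\mapsto x\cdot w$. Words act on tuples of states coordinatewise.

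\begin{defn}
For $d\in\{1,2\}$, let $M_d$ be the stochastic matrix on $V^d$ given by
$$M_d(p,z)=\Av_{a\in\Sigma}\,1(p\cdot a=z).$$
Let $W_d\subseteq V^d$ be the set of tuples with distinct coordinates, and let $Q_d$ be the restriction of $M_d$ to $W_d\times W_d$. We denote the spectral radius of $Q_2$ by $\lambda$.
\end{defn}

Note that $Q_1=M_1$. The diagonal of $V^2$ is closed under $M_2$, which acts there as $M_1$. Given an infinite random word, the {\em meeting time} of $p=(x,x')$ is
$$\tau(p)=\inf\{t\geq 0: x\cdot w_1\cdots w_t=x'\cdot w_1\cdots w_t\},$$
so that $\Pn(\tau(p)>t)=Q_2^t\one(p)$ for $p\in W_2$.

We need one result from the literature on random graphs. Addario-Berry, Balle and Perarnau \cite{ABP} proved that, with high probability, the smallest positive value of the stationary distribution $\pi$ of $M_1$ is $n^{-(1+\eta_r)+o(1)}$, where $\eta_r>0$ is a constant. (That $\pi$ is unique with high probability is known, and also follows from Lemma~\ref{L.Contraction}.) Call $x$ {\em recurrent} if $\pi(x)>0$. Then there is an integer $\kappa=\kappa(r)\geq1$ such that, with high probability,
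\begin{equation}\label{eq:pimin}
\pi(x)\geq n^{-\kappa}\qquad\text{for every recurrent } x.
\end{equation}
If $x$ is recurrent, so is $x\cdot a$ for every letter $a$.

\section{Construction of the automaton and coupling with a tree}\label{S.Coupling}

\subsection{Construction of the coupling}

Call a pair $(x,a)\in V\times\Sigma$ a {\em slot}. We generate the values of $\delta$ only when they are needed. To explore a word from $p\in W_d$, place a walker at each coordinate of $p$. At step $t$ the walkers read the letter $w_t$, one after the other. A walker who needs a slot whose value is not yet known {\em reveals} it by drawing a uniform state. Several words are explored in succession, and revealed values are kept.

A state is {\em seen} if it is a starting state, has been marked in advance, or has been drawn earlier. Drawing a seen state is a {\em collision}. Until the first collision, each revealed slot leads to a new state, so the exploration agrees with that of $d$ disjoint copies of the $r$-ary tree of words. We will need to follow it through the first few collisions as well.

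Two facts will be used repeatedly. First, if at most $K$ slots are revealed and at most $K$ states are seen in total, then, conditionally on any earlier part of the exploration,
\begin{equation}\label{eq:collisions}
P(\text{at least $j$ further collisions})\leq (K^2/n)^j .
\end{equation}
This is a union bound over the draws at which the collisions occur. The second fact is deterministic.

\begin{lemma}\label{L.Fresh}
Suppose the walkers occupy distinct states at each of the times $0,\dots,t-1$. If a walker reveals a slot at step $t'\leq t$ and makes no collision at steps $t',\dots,t-1$, then it reveals a slot at each of the steps $t',\dots,t$. If it makes no collision at step $t$ either, it ends at a state not seen before.
\end{lemma}

\begin{proof}
After a draw without collision the walker stands on a new state, none of whose slots has been revealed. The other walker is elsewhere, so the first one must reveal a slot at its next step. The claim follows by induction.
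\end{proof}

\subsection{The coupling lemmas}

Fix the time scales
$$h=\left\lfloor \tfrac1{10}\log_r n\right\rfloor,\qquad b=50h,\qquad T=4b\leq 20\log_r n .$$
For $d\in\{1,2\}$ define the survival function and the average row
$$s_d=Q_d^T\one,\qquad \nu_d=\Av_{p\in W_d}\,e_pQ_d^T ,$$
where $Q_d^T$ always denotes the $T$th power. The next three lemmas are proved in Section~\ref{S.ProofCoupling}.

\begin{lemma}\label{L.Rows}
With high probability, for $d=1,2$,
$$\sum_{p\in W_d}\big\|e_pQ_d^T-\nu_d\big\|_1\leq n^{d-2/5}\qquad\text{and}\qquad \nu_d(s_d)\geq 1-n^{-1/2}.$$
\end{lemma}

\begin{lemma}\label{L.Entries}
With high probability, $Q_d^T(p,z)\leq n^{-d+1/10}$ for $d=1,2$ and all $p,z\in W_d$.
\end{lemma}

\begin{lemma}\label{L.Rate}
Let $t_0=16T+1$, and let $p$ be the pair of states $(1,2)$. With high probability,
$$\big|n\,\Pn(\tau(p)=t_0)-1\big|\leq n^{-1/4}\qquad\text{and}\qquad \Pn(\tau(p)\geq t_0)\geq 1-n^{-1/4}.$$
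\end{lemma}

Let $\Omega_n$ be the event that \eqref{eq:pimin} and the conclusions of these three lemmas hold, and take $\Omega_n$ to be empty for the finitely many $n$ that are too small for our estimates. This event depends only on $\delta$, and $P(\Omega_n)\to1$. In Sections~\ref{S.Iterations} and~\ref{S.Algorithm} we fix $\delta\in\Omega_n$.

\section{Finitely many iterations}\label{S.Iterations}

\subsection{The slow mode}

By the Perron--Frobenius theorem for nonnegative matrices, there is a function $\psi_2\geq0$ with $Q_2\psi_2=\lambda\psi_2$ and $\max\psi_2=1$. Put $\psi_1=\one$. The following lemma plays the role that the damping factor plays in \cite{CLO}.

\begin{lemma}\label{L.Contraction}
Let $\alpha=n^{-3/10}$. Then $\lambda^{2T}\geq1-3\alpha$ and $\|\psi_2-s_2\|_\infty\leq8\alpha$. Moreover, for $d=1,2$, every $t\geq0$ and every signed measure $\mu$ on $W_d$ with $\mu(\psi_d)=0$,
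\begin{equation}\label{eq:contraction}
\|\mu Q_d^{t}\|_1\leq n^{-\lfloor t/(2T)\rfloor/4}\,\|\mu\|_1 .
\end{equation}
\end{lemma}

\begin{proof}
Drop the index $d$ and let $A=Q^{2T}$. We have
$$e_pA-s(p)\nu=\sum_z Q^T(p,z)\,(e_zQ^T-\nu).$$
Lemmas~\ref{L.Rows} and~\ref{L.Entries} bound the norm of this vector by $\alpha$. Hence, for every $\mu$,
\begin{equation}\label{eq:rankone}
\|\mu A-\mu(s)\nu\|_1\leq\alpha\|\mu\|_1 .
\end{equation}

Let $d=2$, and suppose that $\mu\geq0$ and $\mu(s)\geq\|\mu\|_1/2$. Then \eqref{eq:rankone} and $\nu(s)\geq1-\alpha$ give $(\mu A)(s)\geq(1-3\alpha)\mu(s)$. Also $\|\mu A\|_1\leq\mu(s)$, because $A\one\leq s$. Thus $\mu A$ satisfies the same two hypotheses as $\mu$. Starting from $\mu=\nu$ we obtain $(\nu A^j)(s)\geq(1-3\alpha)^j\nu(s)$ for all $j$, and so $\lambda^{2T}\geq1-3\alpha$.

Next, \eqref{eq:rankone} gives $\|\lambda^{2T}\psi-\nu(\psi)s\|_\infty\leq\alpha$. Evaluating where $\psi=1$ shows that $1-4\alpha\leq\nu(\psi)\leq1$. It follows that $\|\psi-s\|_\infty\leq3\alpha+\alpha+4\alpha$. For $d=1$ the same bound is trivial, since $\psi=s=\one$.

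Finally, if $\mu(\psi)=0$, then $|\mu(s)|\leq8\alpha\|\mu\|_1$, and so $\|\mu A\|_1\leq9\alpha\|\mu\|_1\leq n^{-1/4}\|\mu\|_1$. Multiplication by $Q$ preserves the condition $\mu(\psi)=0$ and does not increase the norm. Iterating proves \eqref{eq:contraction}.
\end{proof}

We can now give the precise form of \eqref{eq:informal}.

\begin{prop}\label{P.OneMode}
On $\Omega_n$ we have $1-\lambda=(1+O(n^{-1/4}))/n$. For every $t\geq80\log_rn$, every $x\in V$ and every signed measure $\mu$ on $V^2$,
\begin{align}
\|e_xM_1^t-\pi\|_1&\leq8r^{-t/640},\label{eq:mixing}\\
\big\|\mu M_2^{t+1}-\lambda\mu M_2^t-(1-\lambda)\mu(\one)\pi_\Delta\big\|_1&\leq8r^{-t/640}\,\|\mu\|_1.\label{eq:onemode}
\end{align}
\end{prop}

\begin{proof}
Any measure of the form $\mu(Q_2-\lambda I)$ annihilates $\psi_2$ and has norm at most $2\|\mu\|_1$. Apply \eqref{eq:contraction} at time $t_0-1=16T$ to $e_p(Q_2-\lambda I)$, where $p=(1,2)$, and take the total mass. This gives
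$$\big|(1-\lambda)\Pn(\tau(p)\geq t_0)-\Pn(\tau(p)=t_0)\big|\leq2n^{-2}.$$
The estimate for $1-\lambda$ follows from Lemma~\ref{L.Rate}.

Now let $j=\lfloor t/(4T)\rfloor\geq1$ and $\theta=n^{-j/4}$. Since $j\geq t/(8T)$, we have $\theta\leq r^{-t/640}$. By \eqref{eq:contraction} with $d=1$, every signed measure $\phi$ on $V$ satisfies
\begin{equation}\label{eq:single}
\|\phi M_1^{2Tj}-\phi(\one)\pi\|_1\leq2\theta\|\phi\|_1,
\end{equation}
which implies \eqref{eq:mixing}.

For \eqref{eq:onemode}, assume $\|\mu\|_1=1$ and let $\mu'=\mu(M_2-\lambda I)M_2^{2Tj}$. Its total mass is $(1-\lambda)\mu(\one)$. Since the diagonal is closed, the restriction of $\mu'$ to $W_2$ equals $\mu|_{W_2}(Q_2-\lambda I)Q_2^{2Tj}$, whose norm is at most $2\theta$. The diagonal part of $\mu'$ thus has mass within $2\theta$ of $(1-\lambda)\mu(\one)$, and it has norm at most 2. Applying \eqref{eq:single} to the diagonal part, we find
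$$\|\mu'M_2^{2Tj}-(1-\lambda)\mu(\one)\pi_\Delta\|_1\leq2\theta+4\theta+2\theta.$$
The remaining $t-4Tj$ iterations fix $\pi_\Delta$ and do not increase the norm.
\end{proof}

In particular, $1/2\leq\lambda\leq1-1/(2n)$.

\subsection{Asymptotic behavior of the meeting time}

\begin{theo}\label{T.Meeting}
On $\Omega_n$, uniformly in $t\geq0$,
$$\max_{p\in V^2}\Pn(\tau(p)>t)=\big(1+O(n^{-1/4})\big)\lambda^t,\qquad \lambda=1-\frac{1+O(n^{-1/4})}{n}.$$
The same asymptotics hold for $\Pn(\tau(p)>t)$ when the two starting states are independent and both uniform, or both distributed according to $\pi$. In these two cases $\tau/n$ converges in distribution to an exponential variable with mean one, and its mean converges to one.
\end{theo}

\begin{proof}
Drop the index $d=2$, and let $\chi$ be a probability vector with $\chi Q=\lambda\chi$. Then $\chi(s)=\lambda^T\geq1-3\alpha$, so $\chi(\psi)\geq1-11\alpha$. For $p\in W_2$ apply \eqref{eq:contraction} to $e_p-(\psi(p)/\chi(\psi))\chi$. With $j=\lfloor t/(2T)\rfloor$, this gives
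$$\big|Q^t\one(p)-\lambda^t\psi(p)/\chi(\psi)\big|\leq3n^{-j/4}.$$
Since $\lambda^t\geq2^{-j-1}$, it follows that
$$\Pn(\tau(p)>t)=\lambda^t\big(s(p)+O(n^{-1/4})\big),\qquad t\geq2T.$$
By Lemma~\ref{L.Rows}, $\Av_p s(p)\geq\Av_p Q^{2T}\one(p)=\nu(s)\geq1-n^{-1/2}$. This proves the claims for the maximum and for uniform starting states when $t\geq2T$. Lemma~\ref{L.Entries} gives $\max_x\pi(x)\leq n^{-9/10}$. So under $\pi\otimes\pi$ the diagonal has mass at most $n^{-9/10}$, and the integral of $1-s$ over $W_2$ is at most $n^{-9/5}n^{3/2}=n^{-3/10}$. This covers stationary starting states. The range $t<2T$ follows by monotonicity, and the last assertion follows from the tail estimate.
\end{proof}

Thus a random word of length $cn$ fails to merge two typical states with probability $e^{-c}+o(1)$. Linear length is enough for any fixed accuracy, while failure probability $n^{-c}$ requires length $(c+o(1))n\log n$.

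\section{Algorithm to learn the automaton}\label{S.Algorithm}

Fix $x_0$, $y$, $m$ and $0<\varepsilon<1/2$. The parameters of the algorithm are
$$N=\lceil n/\varepsilon\rceil,\qquad B=2N^{\kappa+1},\qquad \xi=B^{-16},\qquad \gamma=200\,\xi B,$$
and the least integer $\ell$ such that $\ell-1\geq80\log_rn$ and $8r^{-(\ell-1)/640}\leq\xi$. Note that $r^\ell=N^{O(1)}$, and that $(1-\lambda)\pi(x)\geq1/B$ for every recurrent $x$.

\subsection{Representing the states}

Let $\mathcal H$ be the space of real functions on $\Sigma^\ell$, with norm $\|f\|=(\Av_u f(u)^2)^{1/2}$, and let $\mathcal H_1=\{\beta\in\mathcal H:\Av_u\beta(u)=1\}$. For a signed measure $\phi$ on $V$ define $S\phi\in\mathcal H$ by
$$S\phi(v)=\sum_x\phi(x)\,y(x\cdot v).$$
We call $\sigma_x=Se_x$ the {\em signature} of $x$. It lists the labels of the states reached from $x$ in $\ell$ steps. To each $\beta\in\mathcal H_1$ we associate the signed measure of mass one
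$$\phi_\beta=\Av_{u\in\Sigma^\ell}\,\beta(u)\,(\pi\cdot u).$$
We will use the bounds $\|S\phi\|\leq\|\phi\|_1$, $\|\phi_\beta\|_1\leq\|\beta\|$ and $\|\beta\|\geq1$. The next two lemmas are the two applications of \eqref{eq:onemode} announced in Section~\ref{S.Overview}.

\begin{lemma}\label{L.Represent}
For every recurrent $x$ there is $\beta^x\in\mathcal H_1$ with $\|\beta^x\|\leq B$ and $\|\phi_{\beta^x}-e_x\|_1\leq\xi B$.
\end{lemma}

\begin{proof}
Write $u^-$ for the word $u$ without its first letter, and set
$$\beta^x(u)=\frac{(\pi\cdot u)(x)-\lambda\,(\pi\cdot u^-)(x)}{(1-\lambda)\pi(x)}.$$
Then $|\beta^x(u)|\leq B$, and $\beta^x\in\mathcal H_1$ because $\pi$ is stationary. Let $F_t=(\pi\otimes\pi)M_2^t$, that is,
$$F_t(x,x')=\Av_{u\in\Sigma^t}\,(\pi\cdot u)(x)\,(\pi\cdot u)(x').$$
Averaging $\pi\cdot u$ over the first letter of $u$ gives $\pi\cdot u^-$. Therefore
$$\phi_{\beta^x}(x')=\frac{F_\ell(x,x')-\lambda F_{\ell-1}(x,x')}{(1-\lambda)\pi(x)},$$
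and the claim follows from \eqref{eq:onemode} with $t=\ell-1$.
\end{proof}

\begin{lemma}\label{L.Stable}
If $\phi(\one)=0$, then $\Av_{a\in\Sigma}\|S(\phi\cdot a)\|^2\leq\lambda\|S\phi\|^2+\xi\|\phi\|_1^2$.
\end{lemma}

\begin{proof}
Let $\mu=\phi\otimes\phi$, which has total mass zero and norm $\|\phi\|_1^2$. The left-hand side equals $(\mu M_2^{\ell+1})(y\otimes y)$, and $\|S\phi\|^2=(\mu M_2^\ell)(y\otimes y)$. Apply \eqref{eq:onemode} with $t=\ell$.
\end{proof}

\subsection{The algorithm}

To {\em estimate} the expectation of a function of an example, bounded by one, means to average it over enough new examples to obtain accuracy $\xi r^{-4\ell}$. We use the convention $\sgn0=1$.

\medskip
{\em The Suffix Algorithm:}
\begin{enumerate}
\item If $m\leq4\ell$, estimate the mean of $y(x_0\cdot w)1(w=z)$ for each $z\in\Sigma^m$, output the table of signs, and stop.

\item For each word $z$ of length $2\ell$ or $2\ell+1$, estimate the mean of $y(x_0\cdot w)1(w\text{ ends in }z)$, and let $\hat g(z)$ be $r^{|z|}$ times the estimate. Define linear maps $H$ and $H_a$, $a\in\Sigma$, on $\mathcal H$ by
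$$H\beta(v)=\Av_u\,\beta(u)\hat g(uv),\qquad H_a\beta(v)=\Av_u\,\beta(u)\hat g(uav).$$

\item For $\beta\in\mathcal H_1$, let $U_a\beta$ be the unique minimizer over $\beta'\in\mathcal H_1$ of
$$\|H\beta'-H_a\beta\|^2+\gamma\|\beta'\|^2.$$
Starting from $\beta=\one$, apply the maps $U_a$ along a random word of length $t_*=\lceil2n\log(1/\xi)\rceil$, generated by the algorithm. Do this $B$ times independently, and call the results $\beta_1,\dots,\beta_B$.

\item Define transitions on $\{1,\dots,B\}$ by letting $i\circ a$ be an index $j$ that minimizes $\|H\beta_j-H_a\beta_i\|$. Extend $\circ$ to words.

\item Write each $w\in\Sigma^m$ as $w=uw'v$ with $|u|=|v|=\ell$, and define
$$f_i(w)=\sgn\big(H\beta_{i\circ w'}(v)\big).$$
For each $u\in\Sigma^\ell$ and each $i$, estimate the probability that $w$ begins with $u$ and $f_i(w)\neq y(x_0\cdot w)$. Let $i(u)$ minimize this estimate. Output $f(w)=f_{i(u)}(w)$.
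\end{enumerate}

The output is computed by a DFA with $N^{O(1)}$ states. In step 1 this is a prefix tree. In step 5 the DFA reads $u$ and moves to the index $i(u)$. From then on it stores an index and a queue of the last $\ell$ letters, and it updates the index with each letter that leaves the queue.

Suppose that $m>4\ell$ and that the estimates in step 2 have the stated accuracy. Conditionally on $w$ ending in $z$, the state before $z$ is read has law $e_{x_0}M_1^{m-|z|}$. Hence \eqref{eq:mixing} gives $|\hat g(z)-g(z)|\leq2\xi$, and so
\begin{equation}\label{eq:H}
\|H\beta-S\phi_\beta\|\leq2\xi\|\beta\|,\qquad \|H_a\beta-S(\phi_\beta\cdot a)\|\leq2\xi\|\beta\|.
\end{equation}
We measure how well $\beta$ describes the state $x$ by
$$\Phi(\beta,x)=\|S(\phi_\beta-e_x)\|^2+\frac\gamma2\|\beta\|^2 .$$
The following lemma, proved in Section~\ref{S.ProofFilter}, shows that the maps $U_a$ track the hidden state.

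\begin{lemma}\label{L.Filter}
Assume \eqref{eq:H}. For every $\beta\in\mathcal H_1$ and every recurrent $x$,
$$\Av_{a\in\Sigma}\,\Phi(U_a\beta,\,x\cdot a)\leq\lambda\,\Phi(\beta,x)+\gamma B^2.$$
\end{lemma}

\subsection{Main Result}\label{S.MainResult}

\begin{theo}\label{T.Main}
Fix $r\geq2$. There are a constant $C$ and events $\Omega_n$, depending only on the random transition function and satisfying $P(\Omega_n)\to1$, on which the following holds for every initial state $x_0$, labeling $y$, length $m\geq1$ and $0<\varepsilon<1/2$. Given $n$, $m$, $\varepsilon$ and at most $(n/\varepsilon)^C$ independent examples \eqref{eq:example}, the Suffix Algorithm runs in time polynomial in $n$, $m$ and $1/\varepsilon$. With probability at least $1-\varepsilon$ it outputs a DFA $f$ with at most $(n/\varepsilon)^C$ states such that
$$\Av_{w\in\Sigma^m}\,1\big(f(w)\neq y(x_0\cdot w)\big)\leq\varepsilon.$$
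\end{theo}

\begin{proof}
The algorithm makes $N^{O(1)}$ estimates, each to accuracy $N^{-O(1)}$. By Hoeffding's inequality, $N^{O(1)}$ examples make them all accurate with probability at least $1-\varepsilon/4$. Each $U_a$ is an affine map with rational coefficients, found by solving a linear system of size $N^{O(1)}$. A composition of $t_*$ such maps can be evaluated exactly in polynomial time. This proves the bounds on the resources.

If $m\leq4\ell$, the means in step 1 equal $\pm r^{-m}$, so accurate estimates determine every label. Assume from now on that $m>4\ell$, and condition on accurate estimates in step 2, so that \eqref{eq:H} holds.

We first show that step 3 finds all the recurrent states. For the analysis only, attach to the $i$th run an independent starting state with law $\pi$. Let it read the word of that run, and call the final state $x_i$. The $x_i$ are i.i.d.\ with law $\pi$. By \eqref{eq:pimin}, they include every recurrent state except with probability
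$$n\exp(-Bn^{-\kappa})\leq ne^{-2N}\leq\varepsilon/4.$$
Since $\Phi(\one,x)\leq5$ and $\lambda^{t_*}\leq\xi$, iterating Lemma~\ref{L.Filter} bounds the mean of $\Phi(\beta_i,x_i)$ by $5\xi+2n\gamma B^2\leq405\,\xi B^4$. Markov's inequality then shows that
\begin{equation}\label{eq:accurate}
\Phi(\beta_i,x_i)\leq\xi^{1/2},\qquad i=1,\dots,B,
\end{equation}
except with probability $405\,\xi^{1/2}B^5=405B^{-3}\leq\varepsilon/4$. Assume that both of these events occur.

By \eqref{eq:accurate}, $\xi\|\beta_i\|^2\leq\xi^{1/2}/100$. Bounding one term of the average in Lemma~\ref{L.Stable} by $r$ times the average, we obtain $\|S((\phi_{\beta_i}-e_{x_i})\cdot a)\|^2\leq2r\xi^{1/2}$ for each letter $a$. With $\zeta=2r\xi^{1/4}$, it now follows from \eqref{eq:H} that
\begin{equation}\label{eq:zeta}
\|H\beta_i-\sigma_{x_i}\|\leq\zeta,\qquad \|H_a\beta_i-\sigma_{x_i\cdot a}\|\leq\zeta .
\end{equation}
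Some index $j$ has $x_j=x_i\cdot a$, so the minimum in step 4 is at most $2\zeta$. Therefore
\begin{equation}\label{eq:transition}
\|\sigma_{x_{i\circ a}}-\sigma_{x_i\cdot a}\|\leq4\zeta\qquad\text{for all } i \text{ and } a.
\end{equation}

Next we show that these errors stay small along a random word. Fix $i$ and let
$$D_t=\Av_{w'\in\Sigma^t}\|\sigma_{x_{i\circ w'}}-\sigma_{x_i\cdot w'}\|^2,\qquad D_0=0.$$
Any two signatures are at distance at most 2. Hence \eqref{eq:transition} and Lemma~\ref{L.Stable} give, for every index $j$ and state $x$,
$$\Av_a\|\sigma_{x_{j\circ a}}-\sigma_{x\cdot a}\|^2\leq\Av_a\|\sigma_{x_j\cdot a}-\sigma_{x\cdot a}\|^2+16\zeta\leq\lambda\|\sigma_{x_j}-\sigma_x\|^2+4\xi+16\zeta.$$
Thus $D_{t+1}\leq\lambda D_t+20\zeta$, and $D_t\leq40n\zeta$ for all $t$. A real number whose sign differs from a label is at distance at least one from that label. Using \eqref{eq:zeta}, we conclude that for every $t$,
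\begin{equation}\label{eq:error}
\Av_{w'\in\Sigma^t,\,v\in\Sigma^\ell}\,1\Big(\sgn\big(H\beta_{i\circ w'}(v)\big)\neq y(x_i\cdot w'v)\Big)\leq2\zeta^2+2D_t\leq100\,n\zeta.
\end{equation}

Finally, by \eqref{eq:mixing}, the state $x_0\cdot u$ is recurrent for all but a fraction $\xi$ of the words $u\in\Sigma^\ell$. For each such $u$ there is an index $i$ with $x_i=x_0\cdot u$. By \eqref{eq:error}, some assignment of indices to prefixes therefore has error at most $\xi+100n\zeta$. Step 5 minimizes the estimated error separately for each prefix, so with accurate estimates it loses at most $2r^\ell\cdot\xi r^{-4\ell}\leq2\xi$ against this assignment. The error of $f$ is at most $3\xi+200rnB^{-4}\leq\varepsilon$. The three failure probabilities add up to at most $3\varepsilon/4$.
\end{proof}

\begin{remark}
(i) The algorithm sees the data only through expectations of inverse polynomial accuracy, so it is a statistical query algorithm. By \cite{Kearns}, it can be made to tolerate labels that are flipped independently with any fixed probability below $1/2$. It also follows that the lower bound of \cite{AEKR} does not extend to uniform words.

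(ii) The constant $C$ given by the proof is very large, and we have not tried to reduce it. The output may have more than $n$ states.

(iii) The probability that no state has two slots with the same value is bounded away from zero. Theorems~\ref{T.Meeting} and~\ref{T.Main} therefore also hold for random automata without parallel edges.
\end{remark}

\section{Proofs}\label{S.Proofs}

It remains to prove Lemmas~\ref{L.Rows}--\ref{L.Rate} and Lemma~\ref{L.Filter}.

\subsection{Proofs of the coupling lemmas}\label{S.ProofCoupling}

Call a word of length $t$ {\em clean} for $p\in W_d$ if the $d(t+1)$ states visited by the walkers are all distinct. If this is the first word explored and nothing is marked, it is clean exactly when there is no collision. By \eqref{eq:collisions}, a word of length $O(T)$ is clean with probability $1-O(T^2/n)$.

\medskip
\begin{proof}[Proof of Lemma~\ref{L.Rows}]
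Since $\nu_d(s_d)=\Av_pQ_d^{2T}\one(p)$, we have $E[1-\nu_d(s_d)]=O(T^2/n)$. The second claim follows from Markov's inequality.

For the first claim, let $w,w'$ be independent random words of length $T$, and define
$$\mu_p(z)=\Pn(w\text{ is clean for }p,\ p\cdot w=z).$$
Then $E\|e_pQ_d^T-\mu_p\|_1=O(T^2/n)$. We compare the quantities
$$I(p,p'):=E\sum_z\mu_p(z)\mu_{p'}(z)=P(w\text{ is clean for }p,\ w'\text{ is clean for }p',\ p\cdot w=p'\cdot w')$$
in the two cases where $p'=p$ and where $p'$ shares no state with $p$. Fix $w\neq w'$, and let $L<T$ be the length of their longest common suffix. Explore $w$ first. If it is clean, the revealed slots form $d$ disjoint paths of length $T$.

Suppose that $p'=p$ and that the event defining $I(p,p)$ occurs. At the first letter where $w'$ differs from $w$, every walker reveals a slot. Each walker ends at a state seen before, so by Lemma~\ref{L.Fresh} each makes a collision. More than $d$ collisions have probability $O(T^{2d+2}n^{-d-1})$. Otherwise walker $i$ makes exactly one, at some step $t_i$, and by Lemma~\ref{L.Fresh} it reveals nothing afterwards. Since $w'$ is clean, the collision takes it to one of the paths of $w$, and it then uses only slots revealed by $w$. It must reach the end of the $i$th path at time $T$. Hence the state drawn at step $t_i$ is $p_i\cdot w_1\cdots w_{t_i}$, and $w'$ agrees with $w$ after step $t_i$. In particular, $T-L\leq t_i\leq T$. Each choice of $(t_1,\dots,t_d)$ prescribes the outcomes of $d$ draws. Averaging over the words, we get
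\begin{equation}\label{eq:upper}
I(p,p)\leq n^{-d}E\big[(1+L)^d1(w\neq w')\big]+O(T^6n^{-d-1})+r^{-T}.
\end{equation}

Suppose now that $p'$ shares no state with $p$. With probability $1-O(T^2/n)$, the word $w$ is clean and its paths avoid $p'$. Given this, fix $t_1,\dots,t_d\in\{T-L,\dots,T\}$. Consider the event that, for each $i$, the $i$th walker of $w'$ draws new states before step $t_i$ and draws $p_i\cdot w_1\cdots w_{t_i}$ at step $t_i$. It has probability $n^{-d}(1-O(T^2/n))$, and it implies that $w'$ is clean and $p'\cdot w'=p\cdot w$. These events are disjoint for different choices of $(t_1,\dots,t_d)$. Thus
\begin{equation}\label{eq:lower}
I(p,p')\geq n^{-d}E\big[(1+L)^d1(w\neq w')\big]\big(1-O(T^2/n)\big).
\end{equation}

We have $1+L\leq T$ and $r^{-T}=O(n^{-20})$. By symmetry, $I(p',p')=I(p,p)$. Subtracting \eqref{eq:lower} from \eqref{eq:upper} gives
$$E\sum_z\big(\mu_p(z)-\mu_{p'}(z)\big)^2=2I(p,p)-2I(p,p')=O(T^6n^{-d-1}).$$
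The sum has at most $n^d$ terms, so the Cauchy--Schwarz inequality yields $E\|\mu_p-\mu_{p'}\|_1=O(T^3n^{-1/2})$. Only a fraction $O(1/n)$ of the tuples $p'$ share a state with $p$. Averaging over $p'$, we obtain
$$E\|e_pQ_d^T-\nu_d\|_1=O(T^3n^{-1/2}).$$
Summing over $p$ and using Markov's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L.Entries}]
We first rule out small sets in which a walker could be trapped. Fix $x$, and reveal in breadth-first order the slots of all states at distance less than $h$ from $x$. There are at most $2r^h\leq2n^{1/10}$ such slots, so by \eqref{eq:collisions} two or more collisions have probability $O(n^{-8/5})$. With high probability, then, for every $x$ these slots form a tree with at most one extra edge. In such a graph, a walk from $x$ to a given state is determined by the number of times it uses the extra edge. This gives $M_1^h(x,x')\leq(h+1)r^{-h}$, and so the event
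$$G=\Big\{\max_{x,x'}M_1^h(x,x')\leq n^{-1/11}\Big\}$$
holds with high probability.

Call a set of revealed slots, with their values, {\em thin} if from every state a random word of length $b$ uses only these slots with probability at most $n^{-4}$. This property depends on the revealed values alone. On $G$, every set of at most $120T$ slots is thin. Indeed, $h$ letters use only these slots with probability at most $120Tn^{-1/11}\leq n^{-1/12}$, and $b=50h$.

Fix $p,z\in W_d$, mark the coordinates of $z$ as seen, and explore 60 independent words of length $T$ from $p$. Split each word into two halves of length $2b$. Say that a word {\em succeeds} if it takes $p$ to $z$ and the set of revealed slots is thin at the start of each half. We claim that, given the exploration of the earlier words, a word succeeds with probability $O(T^4n^{-d})$.

Consider the following three events for this word.
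\begin{itemize}
\item[(a)] It makes at least $d$ collisions. This has probability $O(T^4n^{-d})$.
\item[(b)] At the start of some half the revealed set is thin, and some walker uses only that set during the next $b$ steps. This has probability at most $4n^{-4}$.
\item[(c)] The same block of $b$ consecutive letters occurs at two different positions of the word. This has probability at most $T^2r^{-b}=O(T^2n^{-5})$.
\end{itemize}
Suppose that the word succeeds and none of these events occurs. The walkers are always at distinct states, because $z\in W_d$. There is at most one collision, so one of the halves contains none.

We show that every walker reveals a slot during that half. Suppose that some walker does not. Since (b) fails, at some step $t$ among the first $b$ steps of the half it uses a slot that was unknown at the start of the half. The other walker must have revealed this slot, at a step $t'<t$ of the same half. By Lemma~\ref{L.Fresh}, from step $t'$ to the end of the half the other walker traces a path of new states and reveals one slot at each state it leaves. The first walker reveals nothing, so it has to follow this path. Then $w_{t+j}=w_{t'+j}$ for $0\leq j<b$, which is event (c), a contradiction.

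So every walker reveals a slot, and every walker ends at a marked state. By Lemma~\ref{L.Fresh} each of them makes a collision, which is event (a). This contradiction proves the claim.

On $G$, if all 60 words take $p$ to $z$, then all of them succeed. Therefore
$$E\big[1(G)\,Q_d^T(p,z)^{60}\big]=O(T^{240}n^{-60d}).$$
By Markov's inequality, $P(G,\ Q_d^T(p,z)>n^{-d+1/10})=O(T^{240}n^{-6})$. A union bound over the at most $n^4$ choices of $(p,z)$ gives the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L.Rate}]
We have $E[\Pn(\tau(p)<t_0)]=O(T^2/n)$, so the second claim follows from Markov's inequality. For the first, let
$$q=\Pn(\tau(p)=t_0),\qquad \tilde q=\Pn(w_1\cdots w_{t_0-1}\text{ is clean for }p,\ \tau(p)=t_0).$$

Consider the exploration of a word in which each walker reveals a slot before step $t_0$, and the walkers have not met before that step. If there has been no collision, Lemma~\ref{L.Fresh} shows that both reveal a slot at step $t_0$, so they meet with conditional probability $1/n$. If there has been exactly one collision, the walker who did not make it reveals a slot at step $t_0$. A meeting then forces another collision: either this walker draws a seen state, or it draws a new state and the other walker draws that state immediately afterwards. So a meeting at $t_0$ that is preceded by a collision requires two collisions in all, which has probability $O(T^4/n^2)$.

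For the first word explored, both walkers reveal a slot at step 1. Hence
$$E[\tilde q\,]=\frac{1-O(T^2/n)}{n},\qquad E[q-\tilde q\,]=O(T^4/n^2).$$
Suppose that the first word realizes the event defining $\tilde q$, and explore a second, independent word. Each state visited by the first word before time $t_0$ has exactly one revealed slot. Except with probability $r^{-16T}$, the two words differ within their first $t_0-1$ letters, and at the first difference both walkers reveal a slot. The previous paragraph applies again and gives
$$E[\tilde q^{\,2}]\leq\frac1n\left(\frac1n+O(T^4/n^2)\right).$$
Thus $E[(n\tilde q-1)^2]=O(T^4/n)$, and so $E|nq-1|=O(T^2n^{-1/2})$. Markov's inequality gives the first claim.
\end{proof}

\subsection{Proof of the contraction of the filter}\label{S.ProofFilter}

\begin{proof}[Proof of Lemma~\ref{L.Filter}]
Fix a letter $a$. Let $\beta'=U_a\beta$, and let $\beta^*=\beta^{x\cdot a}$ be given by Lemma~\ref{L.Represent}. By that lemma and \eqref{eq:H},
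\begin{equation}\label{eq:star}
\|H\beta^*-\sigma_{x\cdot a}\|\leq3\xi B.
\end{equation}
In the space $\mathcal H\times\mathcal H$, the point $(H\beta',\sqrt\gamma\beta')$ is the orthogonal projection of $(H_a\beta,0)$ onto the affine subspace $\{(H\tilde\beta,\sqrt\gamma\tilde\beta):\tilde\beta\in\mathcal H_1\}$. By Pythagoras' theorem,
$$\|H\beta^*-H_a\beta\|^2+\gamma\|\beta^*\|^2=\|H\beta'-H_a\beta\|^2+\gamma\|\beta'\|^2+\|H\beta'-H\beta^*\|^2+\gamma\|\beta'-\beta^*\|^2.$$
Dropping two nonnegative terms, we get
\begin{equation}\label{eq:pyth}
\|H\beta'-H\beta^*\|^2+\gamma\|\beta'\|^2\leq\|H_a\beta-H\beta^*\|^2+\gamma B^2.
\end{equation}

We now compare both sides with the true errors, using the inequality $\|f\|^2\leq\|f'\|^2+2\|f\|\,\|f-f'\|$. The vector $S(\phi_{\beta'}-e_{x\cdot a})$ has norm at most $2\|\beta'\|$. By \eqref{eq:H} and \eqref{eq:star}, it is within $5\xi B\|\beta'\|$ of $H\beta'-H\beta^*$. Hence
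$$\|S(\phi_{\beta'}-e_{x\cdot a})\|^2\leq\|H\beta'-H\beta^*\|^2+20\,\xi B\|\beta'\|^2 .$$
Since $20\xi B\leq\gamma/2$, the left-hand side of \eqref{eq:pyth} is at least $\Phi(\beta',x\cdot a)$.

Similarly, $H_a\beta-H\beta^*$ is within $5\xi B\|\beta\|$ of $S((\phi_\beta-e_x)\cdot a)$, and so has norm at most $3\|\beta\|$. Then \eqref{eq:pyth} gives
$$\Phi(\beta',x\cdot a)\leq\|S((\phi_\beta-e_x)\cdot a)\|^2+30\,\xi B\|\beta\|^2+\gamma B^2.$$
The measure $\phi_\beta-e_x$ has mass zero and norm at most $2\|\beta\|$. Averaging over $a$ and using Lemma~\ref{L.Stable}, we obtain
$$\Av_a\Phi(U_a\beta,x\cdot a)\leq\lambda\|S(\phi_\beta-e_x)\|^2+34\,\xi B\|\beta\|^2+\gamma B^2.$$
The lemma follows, because $34\,\xi B\leq\gamma/4\leq\lambda\gamma/2$.
\end{proof}

\end{document}
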